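\documentclass[10pt,oneside]{amsart}
\usepackage[a4paper,text={140mm,220mm},centering]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cR{\mathcal{R}}
\def\cO{\mathcal{O}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Hyperbolic volume, Whitney towers and concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that hyperbolic volume obstructs topological concordance, with sharp bounds. The Borromean rings, and certain 2-bridge links of arbitrarily large volume, have least volume among all links with the same nilpotent peripheral system, and hence among all links that are Whitney tower concordant to them in every order. For the Borromean rings the towers may lie in rational homology cobordisms. A 2-bridge knot with prime determinant has least volume in its concordance class, and its $A$-polynomial divides that of every concordant knot. The knot concordance group is not generated by knots of bounded volume. Every hyperbolic 3-manifold has a finite cover of least volume in its homology cobordism class.
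\end{abstract}

\maketitle

\section{Introduction}

Links in $S^3$ are studied with two very different sets of tools. In dimension 3 the exterior is cut into geometric pieces, and its complexity is measured by hyperbolic volume. In dimension 4 links are taken up to concordance, and the classical invariants of topological concordance come from nilpotent and solvable quotients of the link group. The nilpotent quotients give Milnor's invariants~\cite{Mil}.

Whitney towers express the 4-dimensional meaning of these invariants. Conant, Schneiderman and Teichner computed the first nonvanishing ones from a tower in $D^4$~\cite{CST}. Cha proved that the invariants of order $\le n$ vanish exactly when the link bounds a twisted Whitney tower of order $n+1$ in a rational homology 4-ball~\cite{Cha}. Here we ask what the whole sequence of invariants knows, and whether any hyperbolic geometry survives in a concordance class. One might expect that none does. Volume is defined by bounded cohomology, which vanishes for solvable groups, and it can be raised at will within a knot concordance class~\cite{SW}.

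Our main result says that the nilpotent quotients, taken together, can determine exactly how far the volume can be lowered. We need some notation. Write $\vol(L)$ for the sum of the volumes of the hyperbolic pieces of the exterior of a link $L$. Let $G$ be the group of $L$, with lower central series $\{G_k\}$ and meridian-longitude pairs $(\mu_i,\lambda_i)$. Use primes for a second link $L'$ with the same number of components. Call $L$ and $L'$ \emph{Milnor equivalent} if for every $k$ there is an isomorphism $G'/G'_k\to G/G_k$ taking each pair $(\mu'_i,\lambda'_i)$ to a conjugate of $(\mu_i,\lambda_i)$. This is the structure from which Milnor extracted his residues~$\bar\mu$. Call the links \emph{rationally Milnor equivalent} if the same holds for the Malcev completions $(G/G_k)\otimes\Q$.

Let $\cR(G)=\Hom(G,\SL_2(\C))$. When $L$ is hyperbolic, a \emph{holonomy representation} is a lift to $\SL_2(\C)$ of a discrete faithful representation, and a \emph{canonical component} is an irreducible component of $\cR(G)$ containing one.

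\begin{theoremalpha}\label{thm:A}
Let $L$ be a hyperbolic link and $L'$ any link.
\begin{enumerate}
\item Suppose a canonical component of $L$ contains the trivial representation. If $L'$ is rationally Milnor equivalent to $L$, then $\vol(L')\ge\vol(L)$. This applies if, for every $n$, the links are order $n$ Whitney tower concordant in some rational homology $S^3\times I$.
\item Suppose a canonical component of $L$ contains a representation whose image is a finite $p$-group for some prime $p$. If $L'$ is Milnor equivalent to $L$, then $\vol(L')\ge\vol(L)$. This applies if the links are order $n$ Whitney tower concordant in $S^3\times I$ for every $n$, and in particular if they are concordant.
\end{enumerate}
\end{theoremalpha}

Theorem~\ref{thm:A} is proved in Sections~\ref{sec:towers} and~\ref{sec:proofA}. The next result, proved in Section~\ref{sec:examples}, supplies links to which it applies.

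\begin{theoremalpha}\label{thm:B}
\leavevmode
\begin{enumerate}
\item The Borromean rings satisfy the hypothesis of Theorem~\textup{\ref{thm:A}(1)}.
\item Every hyperbolic 2-bridge link whose determinant is a power of $2$ satisfies the hypothesis of Theorem~\textup{\ref{thm:A}(2)}. The volumes of these links are unbounded.
\item A hyperbolic 2-component 2-bridge link with irreducible Riley polynomial satisfies the hypothesis of Theorem~\textup{\ref{thm:A}(2)} if its linking number is not $\pm1$, and that of Theorem~\textup{\ref{thm:A}(1)} if its linking number is zero.
\item Each hypothesis passes from $L$ to any link whose exterior finitely covers that of $L$.
\end{enumerate}
\end{theoremalpha}

Thus every link rationally concordant to the Borromean rings has volume at least $7.327\ldots$, the volume of the Borromean rings. The exclusion in (3) is necessary, since a 2-component link with linking number $\pm1$ is Milnor equivalent to a Hopf link.

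\subsubsection*{Volume and concordance of knots}

All knots are Milnor equivalent. Nevertheless the same phenomenon occurs for them, and more than the volume survives. Denote by $A_K$ the $A$-polynomial of a knot $K$~\cite{CCGLS}.

\begin{theoremalpha}\label{thm:C}
Let $K$ be a 2-bridge knot with prime determinant, and let $K'$ be any knot topologically concordant to $K$.
\begin{enumerate}
\item $\vol(K')\ge\vol(K)$. More strongly, if $K'=J_1\#\cdots\#J_r$, then $\vol(J_i)\ge\vol(K)$ for some $i$.
\item $A_K$ divides $A_{K'}$.
\end{enumerate}
Consequently, neither the topological nor the smooth knot concordance group is generated by knots of bounded volume.
\end{theoremalpha}

Slopes of sides of the Newton polygon of $A_{K'}$ are boundary slopes of $K'$~\cite{CCGLS}. So, for instance, every knot concordant to the figure eight knot has essential surfaces with boundary slopes $4$ and $-4$ in its exterior. Theorem~\ref{thm:C} fails for determinant $9$, as the stevedore knot is slice. It also fails for rational concordance, as the figure eight knot is rationally slice~\cite{ChaMem}. It is deduced in Section~\ref{sec:knots} from Theorem~\ref{thm:dihedral}, which is not restricted to 2-bridge knots.

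Gordon asked whether volume is monotone under \emph{ribbon} concordance~\cite{Gor}, and Agol and Ren proved this for fibered knots~\cite{AR}. Theorem~\ref{thm:C} needs no assumption on the concordance or on the knot at its other end. We know of no earlier determination of a positive minimum of the volume on a concordance class, except through the classification of the smallest hyperbolic manifolds.

\subsubsection*{Volume and homology cobordism}

After passing to a finite cover, the phenomenon holds for all hyperbolic 3-manifolds. For a cusped manifold we use its compact core, and cobordisms are products on the boundary.

\begin{theoremalpha}\label{thm:D}
Let $N$ be an oriented hyperbolic 3-manifold of finite volume. For all but finitely many primes $p$, there is a finite cover $M$ of $N$ such that $\vol(M')\ge\vol(M)$ for every $M'$ that is topologically $\Z/p$-homology cobordant to $M$. Every finite cover of $M$ has the same property.
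\end{theoremalpha}

The proof is in Section~\ref{sec:cobordism}. In the smooth category, Floer theory relates homology cobordism of homology spheres to their geometry~\cite{Lin,MNT}. Theorem~\ref{thm:D} is independent of those methods.

\subsubsection*{Remarks on the proofs}

We start from a representation with finite image, which can be carried from one link to the other. We show that its formal deformations are carried along too. Formal solutions of algebraic equations can be made algebraic, so the correspondence continues along a whole curve of representations, out to the hyperbolic structure. There the volume is read off.

Several ingredients are known. That representations through finite $p$-groups extend over concordances follows from Stallings' theorem~\cite{Sta} and was exploited by Levine~\cite{Lev}. The germ of $\cR(G)$ at the trivial representation depends only on the Malcev completion~\cite{DP}, and Rozansky related the Chern--Simons functional near that point to Milnor's invariants~\cite{Roz}. Representation varieties were applied to ribbon concordance in~\cite{Gor,DLVW,Agol}. Transporting representations through a $p$-adic field is a technique from profinite rigidity~\cite{BMRS,Liu}. For knots the starting point is a dihedral representation, as in the work of Casson and Gordon~\cite{CG}. The difficulty is that the branched cover of the concordance may have torsion at the relevant prime. Lemma~\ref{lem:acyclic} overcomes it.

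We do not prove that the minimizers are unique, or that Whitney tower concordance of one finite order suffices in Theorem~\ref{thm:A}. We also do not characterize the links that minimize volume in their classes.

\subsubsection*{Outline}

Section~\ref{sec:reps} treats volumes and deformations of representations. Section~\ref{sec:links} concerns links and Whitney towers, Section~\ref{sec:knots} concerns knots, and Section~\ref{sec:cobordism} concerns homology cobordism.

\section{Volumes and deformations of representations}\label{sec:reps}

Manifolds are compact and oriented, concordances are locally flat, and links are ordered, oriented and zero framed. Groups written $G$ or $\Gamma$ are finitely generated. Given a homomorphism $G\to\Gamma$, a homomorphism defined on $G$ \emph{extends} if it factors through $G\to\Gamma$.

\subsection{A review of volume}

Let $v_3$ be the volume of a regular ideal tetrahedron. For a connected 3-manifold $X$ whose boundary is a possibly empty union of tori, put $\vol(X)=v_3\|X,\partial X\|$, where $\|\cdot\|$ is the simplicial volume. This is the hyperbolic volume when $X$ is hyperbolic, and it equals $\vol(L)$ when $X$ is the exterior of $L$~\cite{Soma}.

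Fix $o\in\mathbb H^3$. The signed volume of the geodesic simplex with vertices $g_0o,\dots,g_3o$ is a 3-cocycle on $\SL_2(\C)$ bounded by $v_3$. Suppose $(W,A)$ has the homotopy type of a finite CW pair, $W$ is connected, and the components of $A$ have abelian fundamental groups. Then $H^3_b(W,A;\R)\to H^3_b(W;\R)$ is an isometric isomorphism~\cite[Theorem~2]{BBF}. So each $\rho\in\cR(\pi_1W)$ determines a class $\omega_\rho\in H^3_b(W,A;\R)$ of norm at most $v_3$, natural under maps of such pairs. Following~\cite{BBI1}, for $X$ as above define
\[
\Vol(X,\rho)=\langle\omega_\rho,[X,\partial X]\rangle .
\]
We use the same letter for a representation and its restrictions.

\begin{lemma}\label{lem:vol}
\leavevmode
\begin{enumerate}
\item $|\Vol(X,\rho)|\le\vol(X)$, and $\Vol(X,\rho)=0$ if $\rho$ has finite image.
\item If $f\colon(X',\partial X')\to(X,\partial X)$ has degree one, then $\Vol(X',\rho f_*)=\Vol(X,\rho)$.
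\item If $W$ is a cobordism from $X$ to $X'$ which is a product on the boundary, and $\rho\in\cR(\pi_1W)$, then $\Vol(X,\rho)=\Vol(X',\rho)$.
\item If $M=X\cup_\partial-X'$ and $\rho\in\cR(\pi_1M)$, then $\Vol(M,\rho)=\Vol(X,\rho)-\Vol(X',\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The norm bound and the vanishing of the real cohomology of finite groups give~(1). The rest is naturality. In (3) take $A=\partial X\times I$, so that the two fundamental classes agree in $H_3(W,A)$. In (4) take $A=\partial X$, so that $[M]$ maps to their difference in $H_3(M,A)$.
\end{proof}

We also use two known facts.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}
\item \textup{\cite{BBI1,BBI2}} If $X$ is hyperbolic, then $\Vol(X,-)$ is continuous on $\cR(\pi_1X)$ and equals $\pm\vol(X)$ at a holonomy representation.
\item \textup{\cite{Rez,BCG}} If $M$ is any closed 3-manifold, then $\Vol(M,-)$ is constant along smooth paths in $\cR(\pi_1M)$.
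\end{enumerate}
\end{theorem}

\subsection{Extending representations}\label{sec:extending}

We recall some standard facts (see~\cite{CS}). Irreducible components of $\cR(G)$ are invariant under conjugation. A closed invariant subset has closed image in the character variety. Irreducible representations with equal characters are conjugate, and the orbit closure of a reducible representation contains a diagonal one with the same character. Any two distinct points of an irreducible variety lie on an irreducible curve, and a cofinite subset of such a curve is dense in the classical topology.

Let $C\subset\cR(G)$ be an irreducible curve through $\rho_0$. Choose a point $c$ over $\rho_0$ on the normalization $\tilde C$, and a local parameter $s$ at $c$. This gives a homomorphism $\rho_s\colon G\to\SL_2(\C[[s]])$ reducing to $\rho_0$, which we call a \emph{branch} of $C$ at $\rho_0$.

\begin{lemma}\label{lem:algebraic}
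Let $G\to\Gamma$ be a homomorphism, let $\rho_s$ be a branch of $C$ at $\rho_0$, and let $\sigma_0\in\cR(\Gamma)$. Suppose that for every $k$ the reduction of $\rho_s$ modulo $s^k$ extends to a homomorphism $\Gamma\to\SL_2(\C[s]/s^k)$ reducing to $\sigma_0$. Then there are a smooth connected curve $D$ and a morphism $D\to\cR(\Gamma)$ whose image contains $\sigma_0$ and restricts onto a cofinite subset of $C$.
\end{lemma}

\begin{proof}
Let $\cO$ be the henselization of the local ring of $\tilde C$ at $c$. For each generator $g$ of $\Gamma$ write $\sigma(g)=\sigma_0(g)+sB_g$ with $B_g$ an unknown matrix. The conditions that $\sigma$ be a homomorphism to $\SL_2$ extending $\rho_s$ are polynomial equations over $\cO$, and finitely many of them suffice. They are solvable modulo $s^k$ for every $k$. By Greenberg's theorem~\cite{Gre}, such a system over a henselian discrete valuation ring of characteristic zero has an exact solution. Its entries are regular functions on a connected \'etale neighborhood $D$ of $c$, and $D\to C$ has cofinite image.
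\end{proof}

The next two lemmas produce the required approximate extensions. We write $\Ad\sigma_0$ for $\mathfrak{sl}_2(\C)$ with the adjoint action through $\sigma_0$.

\begin{lemma}\label{lem:formal}
Let $X\subset W$ be connected spaces of finite CW type, and let $\sigma_0\in\cR(\pi_1W)$ satisfy $H^1(W,X;\Ad\sigma_0)=H^2(W,X;\Ad\sigma_0)=0$. Then every homomorphism $\pi_1X\to\SL_2(\C[[s]])$ reducing to $\sigma_0$ has a unique extension to $\pi_1W$ reducing to~$\sigma_0$.
\end{lemma}

\begin{proof}
Put $G=\pi_1X$ and $\Gamma=\pi_1W$, and take coefficients in $\Ad\sigma_0$. The hypothesis says that $H^2(W)\to H^2(X)$ is injective and that the restriction $Z^1(\Gamma)\to Z^1(G)$ of cocycles is bijective. As $H^2(\Gamma)$ injects into $H^2(W)$, the map $H^2(\Gamma)\to H^2(G)$ is injective too.

Suppose an extension is given modulo $s^k$. The obstruction to lifting it modulo $s^{k+1}$ lies in $H^2(\Gamma)$ and restricts to zero on $G$, so it vanishes. The lifts form a torsor over $Z^1(\Gamma)\cong Z^1(G)$. Hence exactly one has the prescribed restriction.
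\end{proof}

\begin{lemma}\label{lem:prop}
Suppose every homomorphism from $G$ to a finite $p$-group extends over $G\to\Gamma$. Then so does every homomorphism from $G$ to a pro-$p$ group $P$.
\end{lemma}

\begin{proof}
For each open normal subgroup $U\subset P$, the extensions $\Gamma\to P/U$ form a nonempty finite set. The inverse limit of these sets is nonempty.
\end{proof}

We will use the following fact about fields. A finitely generated subfield $F\subset\C$ embeds in a finite extension $E$ of $\Q_p$. For any such embedding there is a field embedding $E\to\C$ that is the identity on $F$, since $F$ is countable and $E$ has the cardinality of $\C$.

\section{Milnor invariants and volume}\label{sec:links}

In this section we prove Theorems~\ref{thm:A} and~\ref{thm:B}. The exteriors of $L$ and $L'$ are denoted by $X$ and $X'$.

\subsection{Whitney tower concordance and nilpotent quotients}\label{sec:towers}

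For the definition of twisted Whitney tower concordance, see~\cite[Section~2.1]{Cha}. Framed towers and concordances are special cases. The following extends~\cite[Theorem~3.10]{Cha} from disks to annuli.

\begin{theorem}\label{thm:towers}
Let $R=\Z$ or $\Q$. Suppose that for every $n$ the links $L$ and $L'$ are order $n$ twisted Whitney tower concordant in some $R$-homology $S^3\times I$. Then they are Milnor equivalent if $R=\Z$, and rationally Milnor equivalent if $R=\Q$.
\end{theorem}

\begin{proof}
Let $T$ be a split tower of order $n\ge1$ from $L$ to $L'$ in an $R$-homology $S^3\times I$. Let $W$ be its exterior and $\Gamma=\pi_1W$. We use two facts from the proofs of \cite[Lemmas~3.9 and~3.11]{Cha}.
\begin{itemize}
\item[(a)] Up to homotopy, $T$ is the disjoint union of its order zero surfaces with 1-cells attached. Each 1-cell has a dual torus in $W$ whose standard basis curves lie in $\Gamma_j$ and $\Gamma_{n+2-j}$ for some $j$.
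\item[(b)] The intersection points and Whitney arcs on an order zero surface lie in disjoint subdisks, and the pushoffs of the boundaries of these subdisks lie in $\Gamma_{n+1}$.
\end{itemize}
Those proofs involve only the Whitney disks and the subdisks, so they apply when the order zero surfaces are annuli.

The ambient manifold is $R$-acyclic relative to the sphere containing $L$. Excision and duality in a regular neighborhood of $T$ therefore give
\[
H_i(W,X;R)\cong H^{3-i}(T,L';R).
\]
The annuli collapse to $L'$. By (a), $H_1(W,X;R)=0$, and $H_2(W,X;R)$ is generated by the dual tori. These are absolute classes. So $H_1(X;R)\to H_1(W;R)$ is an isomorphism, and $H_2(W;R)$ is generated by the tori and the image of $H_2(X;R)$. The tori vanish in $H_2(\Gamma/\Gamma_{n+1})$ by~\cite[Lemmas~2.1 and~2.3]{FT}.

Dwyer's theorem~\cite{Dwy} (for $R=\Q$, see~\cite{CH}) says the following. Suppose $G\to\Gamma$ is an isomorphism on $H_1(-;R)$, and $H_2(\Gamma;R)$ is generated by the image of $H_2(G;R)$ and the kernel of $H_2(\Gamma;R)\to H_2(\Gamma/\Gamma_k;R)$. Then $G/G_{k+1}\to\Gamma/\Gamma_{k+1}$ is an isomorphism, after Malcev completion if $R=\Q$. In this sense $G/G_{n+1}\cong\Gamma/\Gamma_{n+1}$, and by symmetry $G'/G'_{n+1}\cong\Gamma/\Gamma_{n+1}$.

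Let $P$ be the $i$th annulus minus the subdisks in (b). Its normal circle bundle is a copy of $P\times S^1$ in $W$, which contains peripheral tori of $L_i$ and $L'_i$. Modulo the pushoffs in (b), the group $\pi_1(P\times S^1)$ is $\Z^2$, with basis $(\mu_i,\lambda_i)=(\mu'_i,\lambda'_i)$. So these pairs are conjugate in $\Gamma/\Gamma_{n+1}$.
\end{proof}

For a locally flat concordance the same argument applies, with no 1-cells and no subdisks.

\subsection{Proof of Theorem~\ref{thm:A}}\label{sec:proofA}

By Theorem~\ref{thm:towers} it suffices to treat Milnor equivalent links, rationally so in case (1).

Glue the exteriors by matching meridians and longitudes, to form the closed oriented manifold $M=X\cup_\partial-X'$. Its group $\Gamma$ is obtained from $G*G'$ by adding generators $t_i$, with $t_1=1$, and the relations
\[
\mu'_i=t_i\mu_it_i^{-1},\qquad \lambda'_i=t_i\lambda_it_i^{-1}.
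\]
Take an isomorphism as in the definition of Milnor equivalence, and conjugate it so that it matches the first pairs exactly. Sending each $t_i$ to the $i$th conjugating element defines a homomorphism $r_k$ from $\Gamma$ to $(G/G_k)\otimes\Q$ in case (1), and to $G/G_k$ in case (2). Its restriction to $G$ is the natural map.

Let $\rho_0$ be the representation in the hypothesis. Choose an irreducible curve $C\subset\cR(G)$ through $\rho_0$ and a holonomy representation, and a branch $\rho_s$ of $C$ at $\rho_0$. We claim that the hypothesis of Lemma~\ref{lem:algebraic} holds for some $\sigma_0$ with finite image.

\smallskip\noindent\emph{Case 1.}
Modulo $s^k$, the branch takes values in the kernel of $\SL_2(\C[s]/s^k)\to\SL_2(\C)$. This group is uniquely divisible and nilpotent of class less than $k$. So the reduction factors through $(G/G_k)\otimes\Q$, and $r_k$ extends it to $\Gamma$. The claim holds with $\sigma_0$ trivial.

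\smallskip\noindent\emph{Case 2.}
Fix $k$. The image $\Lambda$ of $\rho_s$ modulo $s^k$ lies in $\SL_2(F[s]/s^k)$ for a finitely generated field $F\subset\C$. Choose $F\subset E\subset\C$ with $E$ a finite extension of $\Q_p$, and let $\cO_E$ be the valuation ring of $E$. The kernel $\Lambda_0$ of $\Lambda\to\rho_0(G)$ has finite index, so it is finitely generated. Put $\tilde s=p^{-N}s$. For large $N$, the generators of $\Lambda_0$ lie in
\[
\ker\{\SL_2(\cO_E[\tilde s]/\tilde s^k)\to\SL_2(\cO_E)\},
\]
which is a pro-$p$ group. Hence the closure $P$ of $\Lambda$ in $\SL_2(E[s]/s^k)$ is an extension of the $p$-group $\rho_0(G)$ by a pro-$p$ group, and is pro-$p$.

Every homomorphism from $G$ to a finite $p$-group factors through some $G/G_j$, so it extends to $\Gamma$ by $r_j$. By Lemma~\ref{lem:prop}, the map $G\to P$ extends to $\Gamma\to P\subset\SL_2(\C[s]/s^k)$. Modulo $s$ this extension is one of the finitely many homomorphisms $\Gamma\to\rho_0(G)$. One of them, $\sigma_0$, occurs for infinitely many $k$, and hence for all $k$ by truncation. This proves the claim.

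\smallskip
Let $D\to\cR(\Gamma)$ be given by Lemma~\ref{lem:algebraic}. The function $\Vol(M,-)$ is constant on $D$ by Theorem~\ref{thm:known}(2), and it vanishes at $\sigma_0$. By Lemma~\ref{lem:vol}, every $\sigma$ in the image of $D$ satisfies
\[
|\Vol(X,\sigma)|=|\Vol(X',\sigma)|\le\vol(L').
\]
So $|\Vol(X,\rho)|\le\vol(L')$ for all but finitely many $\rho\in C$. Let $\rho$ tend to the holonomy representation. Theorem~\ref{thm:known}(1) gives $\vol(L)\le\vol(L')$. \qed

\subsection{The Borromean rings and 2-bridge links}\label{sec:examples}

\begin{proof}[Proof of Theorem~\ref{thm:B}\textup{(1)}]
With $[g,h]=ghg^{-1}h^{-1}$, the standard diagram gives
\[
G=\langle a,b,c\mid [a,[b,c^{-1}]],\ [b,[c,a^{-1}]],\ [c,[a,b^{-1}]]\rangle .
\]
Identify $2\times2$ matrices with complex quaternions $\C\oplus\C^3$, so that $uv=-\langle u,v\rangle+u\times v$ for vectors $u$ and $v$. Consider triples $a=x+u$, $b=x+v$, $c=x+w$ in $\SL_2(\C)$ such that the three inner products of distinct vectors have a common value $h$. Put $e=1-x^2$, which is the square of the length of each vector, and put $\delta=\langle u,v\times w\rangle$. The Gram determinant gives
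\begin{equation}\label{eq:gram}
\delta^2=(e-h)^2(e+2h).
\end{equation}
Assume $\delta\ne0$. Multiplying $bc^{-1}$ by $b^{-1}c$, we find that the vector part of $[b,c^{-1}]$ is
\[
-2(x^2+h)\,v\times w+2x(e-h)(v+w).
\]
Also $\delta\,v\times w=(e^2-h^2)u-h(e-h)(v+w)$. The first relation says that the vector part is a multiple of $u$. Since $e\ne h$, this is equivalent to
\begin{equation}\label{eq:bor}
x\delta=-h(x^2+h).
\end{equation}
By cyclic symmetry the other two relations are equivalent to~\eqref{eq:bor} as well. Eliminating $\delta$ gives
\begin{equation}\label{eq:curve}
h^4+x^2(3-2x^2)h^2-x^2(1-x^2)^3=0 .
\end{equation}
A polynomial $h^4+\alpha h^2+\beta$ is irreducible over a field of characteristic zero if neither $\beta$ nor $\alpha^2-4\beta$ is a square. Here these are $-x^2(1-x^2)^3$ and $x^2(4-3x^2)$, which are not squares in $\C(x)$. So \eqref{eq:curve} defines an irreducible curve.

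Let $B$ be its part where $x\ne0$, and define $\delta$ on $B$ by~\eqref{eq:bor}. Then \eqref{eq:gram} holds, so each point with $\delta\ne0$ is realized by a triple, which is a representation of $G$. Its character is determined by the traces $2x$ of $a,b,c$, the traces $2(x^2-h)$ of $ab,bc,ca$, and the trace $2(x^3-3xh-\delta)$ of $abc$. We obtain a morphism from $B$ to the character variety of $G$. It sends $(1,0)$ to the trivial character.

Choose a holonomy representation in which $a,b,c$ have trace $2$. By Mostow--Prasad rigidity, the cyclic permutation of the generators is induced by an isometry. It has order dividing 3, so it preserves orientation. Hence the three inner products agree, and the representation has the above form with $x=1$ and $e=0$. We have $h\ne0$, since otherwise $u,v,w$ would be proportional and the image abelian. So $\delta\ne0$, and the holonomy character lies in the image of $B$.

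Some irreducible component of the preimage in $\cR(G)$ of the closure of this image dominates it. That component is closed and invariant. By the facts recalled in Section~\ref{sec:extending}, it contains both the holonomy representation and the trivial one.
\end{proof}

We turn to 2-bridge knots and links, following Riley~\cite{Ril}. If the determinant is $d$, the group has a presentation $\langle a,b\mid r\rangle$ with $a$ and $b$ meridians~\cite{BZ}. Here $r=waw^{-1}b^{-1}$ for a knot, and $r=awa^{-1}w^{-1}$ for a 2-component link. In both cases $r$ is a word of length $2d$ in which $a^{\pm1}$ and $b^{\pm1}$ alternate. For a link, $w$ is a palindrome. A character is determined by $(x,y,z)=(\tr a,\tr b,\tr ab)$.

\begin{lemma}\label{lem:traceless}
Let $G$ be the group of a 2-bridge knot or link with $m$ components and determinant $d$. Let $Z$ be a component of $\cR(G)$ whose characters form a set of dimension at least $m$. Then $Z$ contains a representation with $\tr a=\tr b=0$. Its image in $\mathrm{PSL}_2(\C)$ is a quotient of the dihedral group of order $2d$.
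\end{lemma}

\begin{proof}
Substitute $a=\left(\begin{smallmatrix}\alpha&1\\0&\alpha^{-1}\end{smallmatrix}\right)$ and $b=\left(\begin{smallmatrix}\beta&0\\u&\beta^{-1}\end{smallmatrix}\right)$, so that $z=u+\alpha\beta+(\alpha\beta)^{-1}$. Each product $a^{\pm1}b^{\pm1}$ is linear in $u$, with leading coefficient of the form $\left(\begin{smallmatrix}\pm1&0\\ \ast&0\end{smallmatrix}\right)$. So the polynomial $\tr r\in\C[x,y,z]$ has leading term $\pm z^d$ in $z$. As $\tr r=2$ on the character variety, the map $(x,y)$ is finite there. For a knot, $x=y$. Thus the closed set of characters of $Z$ maps finitely to $\C^m$, and by the dimension hypothesis it maps onto $\C^m$. Take a point over the origin. There $a^2=b^2=-1$, and $G/\langle\!\langle a^2,b^2\rangle\!\rangle=\langle a,b\mid a^2,b^2,(ab)^d\rangle$.
\end{proof}

The lemma applies to a canonical component, whose characters form a set of dimension $m$ by Thurston's theorem~\cite{CS,Thu}.

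\begin{lemma}\label{lem:unbounded}
There are hyperbolic 2-bridge knots with prime determinant, and hyperbolic 2-bridge links with determinant a power of $2$, of arbitrarily large volume.
\end{lemma}

\begin{proof}
For $d$ a large prime or a large power of $2$, choose $q$ prime to $d$ with $|q-(\sqrt2-1)d|\le1$. As $d\to\infty$, the continued fraction of $d/q$ begins with an arbitrarily long string of 2's. So the twist number of the associated reduced alternating diagram tends to infinity. These links are eventually hyperbolic~\cite{Men}, and their volumes grow at least linearly in the twist number~\cite{Lac}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}\textup{(2)--(4)}]
If $d$ is a power of $2$, the representation in Lemma~\ref{lem:traceless} has image of order dividing $4d$. With Lemma~\ref{lem:unbounded} this proves (2).

For (3), the Cayley--Hamilton identity gives $aba=za+b-y$, and similar identities after inverting $a$ or exchanging $a$ and $b$. By induction on length, the palindrome $w$ can be written as $f+ga+\Phi b$ with $f,g,\Phi\in\C[x,y,z]$. The polynomial $\Phi$ is the \emph{Riley polynomial}. Since $aw-wa=\Phi\,(ab-ba)$, it vanishes on nonabelian representations. If it is irreducible, the characters of a canonical component are therefore exactly its zeros.

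Now take $a=\left(\begin{smallmatrix}\alpha&0\\0&\alpha^{-1}\end{smallmatrix}\right)$ and $b=\left(\begin{smallmatrix}\beta&1\\0&\beta^{-1}\end{smallmatrix}\right)$. The upper right entry of $w$ is $\Phi$. Up to a unit it is also the Fox derivative $\partial w/\partial b$ evaluated at $(\alpha^2,\beta^2)$, which is the Alexander polynomial $\Delta_L(\alpha^2,\beta^2)$. Let $\ell$ be the linking number. By the Torres formula, $\Delta_L(t,1)$ is divisible by $(t^{\ell}-1)/(t-1)$. If $\ell=0$, take $\alpha=\beta=1$. If $|\ell|>1$, choose a prime $p$ dividing $\ell$, and take $\beta=1$ and $\alpha$ of $p$-power order with $\alpha^2$ of order $p$. In both cases $\Phi$ vanishes. So the canonical component contains the diagonal representation with this character. It is trivial in the first case, and has image a finite $p$-group in the second.

For (4), restriction to a subgroup of finite index is a morphism of representation varieties. It preserves holonomy representations, the trivial representation, and the property of having image a finite $p$-group.
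\end{proof}

\section{Concordance of knots}\label{sec:knots}

Let $K$ be a knot with exterior $X$, group $G$, meridian $\mu$ and double branched cover $Y$. The group $H_1(Y)$ is the quotient of the Alexander module by $t+1$. So $G$ maps to $H_1(Y)\rtimes\Z$, where $\mu$ generates $\Z$ and acts by $-1$. A character $\chi\colon H_1(Y)\to\C^\times$ defines $\rho_\chi\in\cR(G)$ by
\begin{equation}\label{eq:dihedral}
(h,n)\longmapsto\begin{pmatrix}\chi(h)&0\\0&\chi(h)^{-1}\end{pmatrix}\begin{pmatrix}0&1\\-1&0\end{pmatrix}^n .
\end{equation}
We write $\C_\chi$ for the corresponding rank one local system. This section is devoted to the following result, from which Theorem~\ref{thm:C} will follow.

\begin{theorem}\label{thm:dihedral}
Let $p$ be a prime dividing $|H_1(Y)|$ exactly once, and let $\chi$ be a character of order $p$ with $H_1(Y;\C_\chi)=0$. Let $Z$ be a component of $\cR(G)$ containing $\rho_\chi$. Suppose $W$ is the exterior of a concordance from $K$ to $K'=J_1\#\cdots\#J_r$. Then there are an index $i$ and a subset of $Z$, dense in the classical topology, each member of which extends to a representation of $\pi_1W$ that is abelian on the group of $J_j$ for all $j\ne i$.
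\end{theorem}

\subsection{Acyclic extensions of characters}

Suppose $V$ is a rational homology cobordism from $Y$. If $p$ does not divide $|H_1(V,Y)|$, a standard determinant argument shows that $H_1(V,Y;\C_\psi)=0$ for every character $\psi$ of $p$-power order (compare~\cite{CG,Lev}). We have no control over $H_1(V,Y)$, and in general some extensions of $\chi$ do not have this property. We show that one of them does.

\begin{lemma}\label{lem:acyclic}
Let $(V,Y)$ be a pair of connected spaces of finite CW type with $H_1(V)$ finite. Let $\chi$ be a character of $H_1(Y)$ of $p$-power order that extends to $H_1(V)$. Then $\chi$ has an extension $\psi$ of $p$-power order with $H_1(V,Y;\C_\psi)=0$.
\end{lemma}

\begin{proof}
Let $H$ be the $p$-primary quotient of $H_1(V)$, let $B\subset H$ be the image of $H_1(Y)$, and put $Q=H/B$. Then $Q$ is the $p$-primary quotient of $H_1(V,Y)$, and $\chi$ descends to a character of $B$.

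We may assume that $V$ has a single 0-cell, lying in $Y$. Let $e_1,\dots,e_n$ be the 1-cells outside $Y$. Their classes $x_1,\dots,x_n$ generate $Q$. Consider $C_*=C_*(V,Y;\Z[H])$. With integer coefficients, the image of $\partial_2$ is a subgroup of $\Z^n$ of index $|H_1(V,Y)|$. Choose $c_1,\dots,c_n\in C_2$ whose boundaries augment to a basis of this subgroup. Write $\partial c_j=\sum_i m_{ji}e_i$, and let $\theta=\det(m_{ji})\in\Z[H]$. The augmentation of $\theta$ is $\pm|H_1(V,Y)|$.

Over $\Z[Q]$ the 1-cells of $Y$ are cycles. So $\partial\partial=0$ in the absolute complex of $V$ gives $\sum_i m_{ji}(x_i-1)=0$ in $\Z[Q]$. Multiplying by the adjugate matrix shows that the image $\bar\theta\in\Z[Q]$ satisfies $\bar\theta(x_i-1)=0$ for all $i$. Therefore $\bar\theta=c\sum_{q\in Q}q$ for an integer $c$. Comparing augmentations gives $c\,|Q|=\pm|H_1(V,Y)|$, so $p$ does not divide~$c$.

Let $\theta_B\in\Z[B]$ be the part of $\theta$ supported on $B$. Its augmentation is $c$. Summing over the characters $\psi$ of $H$ that restrict to $\chi$ on $B$, we get
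\[
\sum_\psi\psi(\theta)=|Q|\,\chi(\theta_B).
\]
The values of $\chi$ are powers of a root of unity $\zeta\neq1$ of $p$-power order, and $\Z[\zeta]/(1-\zeta)=\Z/p$. So $\chi(\theta_B)$ reduces to $c\ne0$ in $\Z/p$. Hence $\psi(\theta)\ne0$ for some $\psi$, and then $\partial_2$ is onto with coefficients in $\C_\psi$.
\end{proof}

\subsection{Deforming dihedral representations}

We first record a consequence of Lemma~\ref{lem:formal}.

\begin{lemma}\label{lem:abelian}
Let $J$ be a knot, and let $\rho_0$ be an abelian representation of its group with traceless meridian. Every homomorphism to $\SL_2(\C[[s]])$ reducing to $\rho_0$ is abelian.
\end{lemma}

\begin{proof}
The local system $\Ad\rho_0$ is a sum of rank one systems on which the meridian $\mu$ acts by $\pm1$. Since $\Delta_J(\pm1)\ne0$, the exterior of $J$ is acyclic relative to $\mu$ with these coefficients. By Lemma~\ref{lem:formal} a deformation is determined by its value on $\mu$. Every such value is realized by an abelian deformation.
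\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dihedral}]
Let $V$ be the double cover of $S^3\times I$ branched over the concordance. It is a rational homology cobordism from $Y$ to the double branched cover $Y'$ of $K'$. The characters of $H_1(Y)\oplus H_1(Y')$ that extend to $V$ form a metabolizer $\Lambda$ for the linking form on characters~\cite{CG}. The subgroup $\Lambda_0=\{\alpha\mid(\alpha,1)\in\Lambda\}$ is isotropic, and the projection of $\Lambda$ to the first factor is $\Lambda_0^\perp$. The $p$-primary part of $H_1(Y)$ is $\Z/p$, which has no nonzero isotropic element. So $\Lambda_0$ has order prime to $p$. It follows that $\chi$ extends to $V$, and that every extension is nontrivial on $Y'$.

Choose an extension $\psi$ as in Lemma~\ref{lem:acyclic}, and take coefficients in $\C_\psi$. Vanishing of homology or cohomology with these coefficients is unaffected by replacing $\psi$ with a Galois conjugate. As $p$ is odd, this includes $\psi^{-1}$ and $\psi^2$.

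From $H_1(Y)=0$ and $H_1(V,Y)=0$ we get $H_1(V)=0$. Since $H_0(Y')=0$, also $H_1(V,Y')=0$. By duality $H_3(V,Y)=0$. The groups $H_0(V,Y)$ and $H_4(V,Y)$ vanish, and $(V,Y)$ has Euler characteristic zero. Therefore
\begin{equation}\label{eq:acyclic}
H_*(V,Y;\C_\psi)=0 .
\end{equation}
By duality $H_*(V,Y')=0$ and $H_*(Y)=0$. So $H_*(Y';\C_\psi)=0$ as well.

Now $Y'$ is the connected sum of the double branched covers of the $J_j$. If $\psi$ were nontrivial on two summands, the Mayer--Vietoris sequence of a sphere separating them would give $H_1(Y';\C_\psi)\ne0$. So $\psi$ is nontrivial on exactly one summand, say the $i$th.

The exterior $W$ is a homology circle, and $H_1(V)$ is the quotient of its Alexander module by $t+1$. Formula~\eqref{eq:dihedral} thus defines $\sigma_0=\rho_\psi\in\cR(\pi_1W)$, extending $\rho_\chi$. It is abelian on the group of $J_j$ for $j\ne i$.

Let $(W_2,X_2)$ be the double cover of $(W,X)$. The system $\Ad\sigma_0$ is the sum of the sign representation and the representation induced from the character $\psi^2$ of $W_2$. By Shapiro's lemma, $H^*(W,X;\Ad\sigma_0)$ is a summand of
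\[
H^*(W_2,X_2;\C)\oplus H^*(W_2,X_2;\C_{\psi^2}).
\]
A neighborhood of the branch annulus is a product, so we may replace $(W_2,X_2)$ by $(V,Y)$. The first group vanishes because $V$ is a rational homology cobordism, and the second vanishes by~\eqref{eq:acyclic}.

Let $C\subset Z$ be an irreducible curve through $\rho_\chi$. By Lemma~\ref{lem:formal}, a branch of $C$ at $\rho_\chi$ extends to $\pi_1W$. Lemma~\ref{lem:algebraic} gives a smooth connected curve $D\to\cR(\pi_1W)$ through $\sigma_0$ that restricts onto a cofinite subset of $C$. For $j\ne i$, Lemma~\ref{lem:abelian} shows that the formal expansion of this family at $\sigma_0$ is abelian on the group of $J_j$. This is a Zariski closed condition, so it holds on all of $D$. Every point of $Z$ lies on such a curve $C$, and the theorem follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

Let $K$ be a 2-bridge knot with prime determinant $p$. Then $Y$ is a lens space with fundamental group $\Z/p$. So $H_1(Y;\C_\chi)=0$ for every character $\chi$.

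Let $Z$ be a component of $\cR(G)$ whose characters form a set of positive dimension. By Lemma~\ref{lem:traceless}, $Z$ contains a representation with traceless meridian whose projective image is dihedral or of order two. Such a representation is conjugate to some $\rho_\chi$, so $\rho_\chi\in Z$. If $\chi$ is trivial, Lemma~\ref{lem:abelian}, applied to curves through $\rho_\chi$, shows that $Z$ consists of abelian representations. These all extend to $W$. If $\chi$ is nontrivial, Theorem~\ref{thm:dihedral} applies to $Z$.

For (1) we may assume that $K$ is hyperbolic, since otherwise it is a torus knot and has volume zero. Take $Z$ to be a canonical component, and let $i$ be given by Theorem~\ref{thm:dihedral}. There is a degree one map from the exterior of $K'$ to that of $J_i$ which abelianizes the groups of the other summands. The extensions in Theorem~\ref{thm:dihedral}, restricted to the group of $K'$, factor through it. By Lemma~\ref{lem:vol}(1)--(3), $|\Vol(X,\rho)|\le\vol(J_i)$ for $\rho$ in a dense subset of $Z$. Theorem~\ref{thm:known}(1) gives $\vol(K)\le\vol(J_i)$. The case $r=1$ is the first assertion of (1).

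For (2), let $E(K)\subset(\C^\times)^2$ be the Zariski closure of the set of pairs of eigenvalues of $\rho(\mu)$ and $\rho(\lambda)$ on a common eigenvector, as $\rho$ ranges over $\cR(G)$. This set has dimension one, and $A_K$ is the squarefree polynomial defining its one-dimensional part~\cite{CCGLS}. Each curve in $E(K)$ comes from a component $Z$ as above. A dense subset of $Z$ extends to $W$, and $W$ identifies the meridian and longitude of $K$ with those of $K'$. The pair of eigenvalues varies continuously up to simultaneous inversion, which preserves $E(K')$. So the curve lies in $E(K')$, and $A_K$ divides $A_{K'}$.

Finally, given $v$, Lemma~\ref{lem:unbounded} provides such a knot $K$ with $\vol(K)>v$. Mirroring and reversal preserve volume. So by (1), $K$ is not in the subgroup generated by the knots of volume at most $v$, in either category. \qed

\section{Homology cobordism}\label{sec:cobordism}

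When the holonomy representation itself takes values in a pro-$p$ group, no deformation is needed.

\begin{theorem}\label{thm:prop}
Let $M$ be a hyperbolic 3-manifold with a holonomy representation $\rho\colon\pi_1M\to\SL_2(F)$, where $F\subset\C$ is a number field. Suppose that for some completion $E$ of $F$ at a prime over $p$, the image lies in a pro-$p$ subgroup $P\subset\SL_2(E)$. Then $\vol(M')\ge\vol(M)$ for every $M'$ that is topologically $\Z/p$-homology cobordant to $M$.
\end{theorem}

\begin{proof}
Let $W$ be the cobordism. The map $\pi_1M\to\pi_1W$ is an isomorphism on $H_1(-;\Z/p)$ and onto on $H_2(-;\Z/p)$. By Stallings' theorem~\cite{Sta}, it induces isomorphisms on the quotients by the terms of the mod $p$ lower central series. So every homomorphism from $\pi_1M$ to a finite $p$-group extends to $\pi_1W$. By Lemma~\ref{lem:prop}, $\rho$ extends to $\pi_1W\to P$. Compose with an embedding $E\to\C$ that is the identity on $F$. We obtain $\sigma\in\cR(\pi_1W)$ extending $\rho$. Then Lemma~\ref{lem:vol} and Theorem~\ref{thm:known}(1) give
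\[
\vol(M)=|\Vol(M,\sigma)|=|\Vol(M',\sigma)|\le\vol(M'). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
A holonomy representation of $N$ can be conjugated into $\SL_2(F)$ for a number field $F$~\cite{MR}. For all but finitely many $p$, the images of a finite generating set are integral at the primes over $p$. Let $E$ be the completion at such a prime, with valuation ring $\cO_E$ and residue field $\kappa$. Let $M$ be the finite cover corresponding to the kernel of $\pi_1N\to\SL_2(\kappa)$. The group $\ker\{\SL_2(\cO_E)\to\SL_2(\kappa)\}$ is pro-$p$. So Theorem~\ref{thm:prop} applies to $M$ and to all its finite covers.
\end{proof}

\end{document}
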